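\documentclass[10pt,reqno]{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{assumption}[thm]{Assumption}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand\fR{\mathbf{R}}
\newcommand\fC{\mathbf{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cK{\mathcal{K}}
\newcommand\sgn{\operatorname{sgn}}

\newcommand{\mysection}[1]{\section{#1}
\setcounter{equation}{0}}
\renewcommand{\theequation}{\arabic{section}.\arabic{equation}}

\begin{document}

\title[Parabolic blow-up in one space dimension]
{Parabolic blow-up in one space dimension for operators of arbitrary order $\gamma\geq 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the De Giorgi--Nash theorem for parabolic equations has no analogue for equations of higher order or for systems, even on the real line. For every order $\gamma>2$ and every $p>2$ we construct a real, bounded and uniformly positive coefficient $a(t,x)$ such that a solution of
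$$
u_t=-(-\Delta)^{\gamma/4}\big(a(t,x)(-\Delta)^{\gamma/4}u\big), \quad x\in\fR,
$$
with smooth initial data leaves $L_p$ in finite time. The same holds for the differential equations $u_t=(-1)^{m+1}D^m(aD^mu)$, $m\geq2$. For $u_t=(au_x)_x$ with $|\arg a|\leq\varphi$, such a blow-up is possible if and only if $\cos\varphi<1-2/p$. This determines, in every dimension and for every order $\gamma\geq 2$, which $L_p$-bounds hold for measurable scalar coefficients. We also construct a smooth, uniformly parabolic equation $u_t=(a(|u|^2)u_x)_x$ on the line with a bounded complex-valued solution that loses continuity in finite time.
\end{abstract}

\maketitle

\mysection{Introduction}

By the theorem of Nash \cite{Na}, weak solutions of
$$
u_t=\operatorname{div}(a(t,x)\nabla u), \quad 0<\nu\leq a\leq \nu^{-1},
$$
are locally bounded and H\"older continuous for every real measurable coefficient $a$. The fundamental solution has Gaussian bounds \cite{Ar}. These results are tied to the maximum principle, which is not available for complex coefficients, for systems, or for equations of higher order such as
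\begin{equation}
                    \label{int 1}
u_t=(-1)^{m+1}D^m_x\big(a(t,x)D^m_xu\big), \quad x\in\fR.
\end{equation}

Such equations still behave well if the coefficient depends on only one of the variables. If $a=a(t)$ is bounded and measurable with $\Re a\geq\nu$, then I.~Kim, K.-H.~Kim and S.~Lim \cite{KKL} proved, through a BMO-$L_\infty$ estimate, that
\begin{equation}
                    \label{int 2}
\|u_t\|_{L_p(\fR^{d+1})}+\|(-\Delta)^{\gamma/2}u\|_{L_p(\fR^{d+1})}\leq N\|u_t+a(t)(-\Delta)^{\gamma/2}u\|_{L_p(\fR^{d+1})}
\end{equation}
for every order $\gamma>0$ and every $p\in(1,\infty)$. If $a=a(x)$ is measurable and the dimension is low, then the heat kernel has Gaussian type bounds. This is due to Davies \cite{Da95} for self-adjoint operators of order $2m>d$, and to Auscher, McIntosh and Tchamitchian \cite{AMT} for complex second-order operators with $d\leq2$. In both situations the solution operators are bounded on every $L_p$.

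In this article we allow the coefficient to be measurable in both variables, and we find exactly what remains of this boundedness. We consider
\begin{equation}
                    \label{main eq}
u_t=-P^*\big(a(t,x)Pu\big), \quad x\in\fR^d,
\end{equation}
where $P^*P=(-\Delta)^{\gamma/2}$, $\gamma\geq2$, and $a$ is a scalar function with $|\arg a|\leq\varphi<\pi/2$ whose modulus is bounded above and below. We prove that the solution operators of all such equations are bounded on $L_p$ if and only if
\begin{equation}
                    \label{main cond}
p=2, \qquad\text{or}\qquad \gamma=2\ \text{ and }\ |1-2/p|\leq\cos\varphi.
\end{equation}
The answer does not depend on the dimension. The new part is the necessity, and all our examples are one-dimensional.

Three special cases illustrate the result. First, the equation $u_t=-(a(t,x)u_{xx})_{xx}$ with real $a\in[\nu,1]$ has solutions which start from smooth data and become unbounded. Second, this also happens for $u_t=(a(t,x)u_x)_x$ with a coefficient whose argument is arbitrarily small. Third, the phenomenon does not require an explicit dependence on $(t,x)$. There is a smooth, bounded, symmetric and uniformly positive definite $2\times2$ matrix $B(u)$ for which a bounded smooth solution of
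$$
u_t=(B(u)u_x)_x, \quad x\in\fR,
$$
becomes discontinuous in finite time. See Section \ref{appl} for this and other consequences.

We next describe earlier work. The first counterexamples are elliptic. They are due to De Giorgi \cite{DG} for systems with $d\geq3$, and to Maz'ya \cite{Ma} for equations of order $2m<d$. For time-independent coefficients the semigroup is always bounded on $L_p$ when $|1/2-1/p|\leq m/d$, and this range is optimal; see \cite{Da95,Da97}. Parabolic blow-up for $d\geq3$ was found by Star\'a and John \cite{SJ} for systems and by Frehse and Meinel \cite{FM} for complex equations.

The closest results to ours are those of Mooney. He obtained blow-up for linear and quasilinear systems in the plane \cite{Mo17}. For complex second-order equations with $d\geq2$ he constructed solutions that are as singular as the energy inequality permits \cite{Mo21}; these were used in \cite{BMV} to disprove maximal regularity. For $d=1$, Dong and Li \cite{DL} recently showed that the \emph{gradient} of a solution of a real second-order equation need not be in $L_p$ for a given $p>2$. The solution itself is continuous in that case. To the best of our knowledge, no unbounded or discontinuous solution was known for a uniformly parabolic system with $d=1$, or for a real scalar equation of order $2m\geq d$. The $L_p$-boundedness of the solution operators is a standing hypothesis in the well-posedness theories of \cite{AMP,Za}.

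The inequality $|1-2/p|\leq\cos\varphi$ is the condition of Cialdea and Maz'ya \cite{CM} for $L_p$-contractivity, which is studied under the name of $p$-ellipticity in \cite{CD}. For time-independent coefficients it is far from necessary for boundedness. By (\ref{main cond}), it becomes necessary once time dependence is allowed.

From \cite{Mo17,Mo21} we borrow the use of self-similar, possibly spiraling, solutions from which the coefficient is read off. The way of making an example quasilinear, by recovering the coefficient from the values of the solution, goes back to \cite{SJ,Mo17}. Our profiles are found differently. For $\gamma>2$ we use the operator $(-\Delta)^{\gamma/2}(\partial_t+(-\Delta)^{\gamma/2})^{-1}$ which underlies (\ref{int 2}). On self-similar functions it is the identity plus an integral operator $\cK$ with a continuous kernel. We show that $-\cK$ has a negative principal minor, and this produces the coefficient. The link between principal minors and the reversal of signs is classical in matrix theory \cite{FP}. For $\gamma=2$ the logarithmic derivative of the profile moves slowly along a path in the complex plane, and a path through a saddle point gives the sharp angle.

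We close with notation. We write $\hat f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx$ for the Fourier transform in the space variable, and use the same notation for measures. The $L_2$-Sobolev spaces are denoted by $H^s$, and $H^\infty:=\bigcap_sH^s$. The point mass at $y$ is $\delta_y$, and $\Gamma$ is Euler's function. The letter $N$ stands for finite constants which may change from line to line.

\mysection{Main results}

Let $\gamma\geq2$. If $\gamma=2$ we put $P=\nabla$. If $\gamma>2$ we put $P=(-\Delta)^{\gamma/4}$, and when $\gamma=2m$ we also allow $P=\nabla^m$, the array of all derivatives $D_{i_1}\cdots D_{i_m}$. In each case the symbol $P(\xi)$ is homogeneous, $|P(\xi)|=|\xi|^{\gamma/2}$, and $P^*P=(-\Delta)^{\gamma/2}$. For $d=1$ and $P=\nabla^m$, equation (\ref{main eq}) is (\ref{int 1}). Let $\varphi\in[0,\pi/2)$.

\begin{assumption}[$\varphi$]
                    \label{as 1}
The function $a:(-1,0)\times\fR^d\to\fC$ is measurable, and for some $\nu>0$
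$$
|\arg a(t,x)|\leq\varphi, \qquad \nu\leq|a(t,x)|\leq\nu^{-1}.
$$
\end{assumption}

Under this assumption, by the variational theory of J.-L.~Lions, for each $u_0\in L_2(\fR^d)$ equation (\ref{main eq}) has a unique solution
$$
u\in C([-1,0];L_2)\cap L_2((-1,0);H^{\gamma/2}), \qquad u(-1)=u_0,
$$
and $\|u(t)\|_{L_2}$ is nonincreasing. We set $U_au_0:=u(0)$. We say that $U_a$ is bounded on $L_p$ if $\|U_au_0\|_{L_p}\leq N\|u_0\|_{L_p}$ for all $u_0\in L_2\cap L_p$.

The first two theorems contain the examples. They are proved in Sections \ref{proof high} and \ref{proof second}.

\begin{thm}
                    \label{high thm}
Let $d=1$, $\gamma>2$ and $p\in(2,\infty)$. There exist $\nu>0$, a real function $a\in C^\infty([-1,0)\times\fR)$ with
$$
\nu\leq a\leq1, \qquad a(t,x)=1\ \text{ for }\ |x|\geq|t|^{1/\gamma},
$$
and a real $u_0\in H^\infty$ with the following property. The solution of (\ref{main eq}) with $u(-1)=u_0$ is smooth for $t<0$, and $u(0,\cdot)\notin L_p(-1,1)$.
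\end{thm}

\begin{thm}
                    \label{second thm}
Let $d=1$, $p\in(2,\infty)$ and $\cos\varphi<1-2/p$. There exist $a\in C^\infty([-1,0)\times\fR)$ satisfying Assumption \ref{as 1} $(\varphi)$ and $u_0\in C_c^\infty(\fR)$ such that the solution of
$$
u_t=(a(t,x)u_x)_x, \qquad u(-1)=u_0,
$$
is smooth for $t<0$, and $u(0,x)=c|x|^{-1/p}$ for $0<|x|\leq1$ with a constant $c\neq0$.
\end{thm}

The next theorem concerns a quasilinear equation. Its proof is also in Section \ref{proof second}.

\begin{thm}
                    \label{quasi thm}
There is a smooth function $a:\fR\to\fC$, bounded together with all its derivatives and with $\inf\Re a>0$, such that
\begin{equation}
                    \label{quasi eq}
u_t=\big(a(|u|^2)u_x\big)_x, \quad t<0,\ x\in\fR,
\end{equation}
has a bounded solution $u$ with the following properties.

(i) $u$ is smooth on $((-\infty,0]\times\fR)\setminus\{(0,0)\}$, and for each $t<0$ all derivatives of $u(t,\cdot)$ are bounded.

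(ii) $u(0,x)=c|x|^{-2i}$ with $c\neq0$. In particular, $u(0,\cdot)$ has no limit at $x=0$.
\end{thm}

Finally we state the characterization, which is proved in Section \ref{proof char}.

\begin{thm}
                    \label{char thm}
Let $d\geq1$, $\gamma\geq2$, $\varphi\in[0,\pi/2)$ and $p\in(1,\infty)$. Then $U_a$ is bounded on $L_p(\fR^d)$ for every $a$ satisfying Assumption \ref{as 1} $(\varphi)$ if and only if (\ref{main cond}) holds. In that case every $U_a$ is a contraction on $L_p(\fR^d)$.
\end{thm}

\begin{remark}
The constant $\nu$ in the examples depends on $p$, and in Theorem \ref{second thm} also on $\varphi$. Some dependence is to be expected: for a fixed second-order system, solutions are locally continuous in time with values in $L_p$ for some $p>2$ (see \cite{ABES}). We make no claim for orders $\gamma<2$.
\end{remark}

\mysection{Some fundamental estimates}
                    \label{fund}

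In this section and the next, $d=1$ and $\gamma>2$. Let $k\geq1$ be the smallest integer with $2k\geq\gamma-1$. Since $k-1<(\gamma-1)/2$, every $\mu\in(0,1/2)$ sufficiently close to $1/2$ satisfies $k-1<\gamma/2-1+\mu$. Fix such a $\mu$ and put
$$
\alpha:=\frac12-\frac{1-\mu}{\gamma}, \qquad \alpha_l:=\alpha-\frac l\gamma.
$$
Then $0<\alpha<1/2$, and
\begin{equation}
                    \label{alpha}
\alpha_l>0\quad (0\leq l\leq k-1), \qquad c_\mu:=\frac{\gamma-1}{2\gamma}-\alpha=\frac{1/2-\mu}{\gamma}>0.
\end{equation}
For $h\in C^1(\fR)$ let $\cD h(\xi):=\gamma^{-1}\xi h'(\xi)-\alpha h(\xi)$. This operator commutes with dilations. For a real finite measure $f$ on $[-1,1]$ we define $\cK f$ by
\begin{equation}
                    \label{K def}
\widehat{\cK f}(\xi):=\int_1^\infty e^{-(r-1)|\xi|^\gamma}\,r^{-\alpha-1}\,(\cD\hat f)(r^{1/\gamma}\xi)\,dr.
\end{equation}
In connection with (\ref{K def}) we always write $\rho=(r-1)|\xi|^\gamma$. Two elementary inequalities will be used:
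\begin{equation}
                    \label{elem}
r^{1/\gamma}|\xi|\leq|\xi|+1+\rho, \qquad \int_1^\infty e^{-\rho}(1+\rho)^n\,r^{-\alpha-1}\,dr\leq N(n)(1+|\xi|)^{-\gamma}.
\end{equation}
The first follows from the subadditivity of $s\mapsto s^{1/\gamma}$. For the second, bound the integrand by $Nr^{-\alpha-1}$ if $|\xi|\leq1$ and by $Ne^{-\rho/2}$ if $|\xi|\geq1$.

\begin{lemma}
                    \label{cont lemma}
The function $\cK f$ is real, bounded and continuous. If real measures $f_n$ on $[-1,1]$ have bounded total variations and converge weakly to $f$, then $\cK f_n\to\cK f$ uniformly.
\end{lemma}

\begin{proof}
We have $|\cD\hat f(\xi)|\leq N\|f\|(1+|\xi|)$, where $\|f\|$ is the total variation. Hence by (\ref{elem}),
$$
|\widehat{\cK f}(\xi)|\leq N\|f\|(1+|\xi|)^{1-\gamma}.
$$
The right side is integrable because $\gamma>2$. Also, $\widehat{\cK f}(-\xi)$ is the complex conjugate of $\widehat{\cK f}(\xi)$. This gives the first assertion. Weak convergence implies $\cD\hat f_n\to\cD\hat f$ pointwise, so $\widehat{\cK f_n}\to\widehat{\cK f}$ in $L_1$ by dominated convergence. The lemma is proved.
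\end{proof}

The following lemma is the main step for $\gamma>2$.

\begin{lemma}
                    \label{det lemma}
Let $y_j=j\varepsilon$ and $K_{ij}=(\cK\delta_{y_j})(y_i)$ for $0\leq i,j\leq k$. If $\varepsilon>0$ is small enough, then $\det(-K)<0$.
\end{lemma}

\begin{proof}
Let $f_l$ be the $l$-fold convolution power of $(\delta_0-\delta_\varepsilon)/\varepsilon$, so that $f_0=\delta_0$ and
$$
\hat f_l(\xi)=\Big(\frac{1-e^{-i\varepsilon\xi}}{\varepsilon}\Big)^l.
$$
The measures $f_0,\dots,f_k$ form a basis of the real measures on $\{y_0,\dots,y_k\}$. Therefore $\det(-K)$ has the same sign as the determinant of
$$
b_{jl}:=-\int\cK f_l\,df_j=-\frac1{2\pi}\int_\fR\widehat{\cK f_l}\;\overline{\hat f_j}\,d\xi, \qquad 0\leq j,l\leq k.
$$
Below, $N$ is independent of $\varepsilon\in(0,1/k)$. Put $\omega(\xi):=1+\min(|\xi|,\varepsilon^{-1})$. Direct differentiation gives
$$
|\hat f_l(\xi)|\leq N\omega(\xi)^l, \qquad |\cD\hat f_l(\xi)|\leq N\omega(\xi)^l(1+\varepsilon|\xi|).
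$$
By the first inequality in (\ref{elem}),
\begin{equation}
                    \label{dom 1}
|(\cD\hat f_l)(r^{1/\gamma}\xi)|\leq N\omega(\xi)^l(1+\varepsilon|\xi|)(1+\rho)^{l+1},
\end{equation}
and then by the second,
\begin{equation}
                    \label{dom 2}
|\widehat{\cK f_l}(\xi)\,\hat f_j(\xi)|\leq N\omega(\xi)^{j+l}(1+\varepsilon|\xi|)(1+|\xi|)^{-\gamma}.
\end{equation}
The right side is at most $N(1+|\xi|)^{j+l-\gamma}$ for $|\xi|\leq1/\varepsilon$. Since $\gamma>2$, its integral over $|\xi|\geq1/\varepsilon$ is at most $N\varepsilon^{\gamma-1-j-l}$.

\vspace{2mm}

{\bf Step 1}. Let $j,l\leq k-1$. Then $\theta:=(j+l+1)/\gamma<1$, so the region $|\xi|\geq1/\varepsilon$ contributes $o(1)$ to $b_{jl}$ as $\varepsilon\to0$. We have $\hat f_l\to(i\xi)^l$ and $\cD\hat f_l\to-\alpha_l(i\xi)^l$ pointwise. By (\ref{dom 1}), (\ref{dom 2}) and dominated convergence,
$$
b_{jl}\to M_{jl}:=\frac{\alpha_l}{2\pi}\int_\fR(i\xi)^l\,\overline{(i\xi)^j}\int_1^\infty e^{-(r-1)|\xi|^\gamma}r^{-\alpha_l-1}\,dr\,d\xi.
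$$
This vanishes if $j+l$ is odd. If $j+l$ is even, we use
$$
\int_\fR\xi^{j+l}e^{-s|\xi|^\gamma}d\xi=\frac2\gamma\Gamma(\theta)s^{-\theta}, \qquad
\int_0^\infty\frac{s^{-\theta}\,ds}{(1+s)^{\alpha_l+1}}=\frac{\Gamma(1-\theta)\Gamma(\alpha_l+\theta)}{\Gamma(\alpha_l+1)},
$$
and
$$
\int_\fR\frac{\xi^{j+l}}{1+|\xi|^\gamma}\,d\xi=\frac2\gamma\Gamma(\theta)\Gamma(1-\theta).
$$
Note that $\alpha_l+\theta=\alpha+(j+1)/\gamma$ does not depend on $l$. In both cases we obtain
$$
M_{jl}=\frac{\Gamma(\alpha+(j+1)/\gamma)}{\Gamma(\alpha_l)}\,H_{jl}, \qquad H_{jl}:=\frac1{2\pi}\int_\fR\frac{(i\xi)^l\,\overline{(i\xi)^j}}{1+|\xi|^\gamma}\,d\xi.
$$
The matrix $H$ is the Gram matrix of linearly independent functions, and the row and column factors are positive by (\ref{alpha}). Hence $\det M>0$.

\vspace{2mm}

{\bf Step 2}. Put $\tau:=2k+1-\gamma\in[0,2)$. We claim that for some $c>0$ and all small $\varepsilon$,
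\begin{equation}
                    \label{bkk}
b_{kk}\leq-c\,\varepsilon^{-\tau}\quad\text{if }\tau>0, \qquad b_{kk}\leq-c\log(1/\varepsilon)\quad\text{if }\tau=0.
\end{equation}
Taking $\rho$ as the variable of integration in (\ref{K def}), we get
\begin{equation}
                    \label{K rho}
|\xi|^\gamma\,\widehat{\cK f_k}(\xi)=\int_0^\infty e^{-\rho}r^{-\alpha-1}(\cD\hat f_k)(r^{1/\gamma}\xi)\,d\rho, \qquad r=1+\rho|\xi|^{-\gamma}.
\end{equation}

Suppose first that $\tau>0$. Let $h(\eta):=(1-e^{-i\eta})^k$, so that $\hat f_k(\eta/\varepsilon)=\varepsilon^{-k}h(\eta)$. By (\ref{K rho}), for each $\eta\neq0$,
$$
\varepsilon^{k-\gamma}\,\widehat{\cK f_k}(\eta/\varepsilon)\to|\eta|^{-\gamma}\cD h(\eta) \quad\text{as }\varepsilon\to0.
$$
The region $|\xi|\leq1$ contributes $O(1)$ to $b_{kk}$. In the remaining region we substitute $\xi=\eta/\varepsilon$. By (\ref{dom 2}), the integrand of $\varepsilon^\tau b_{kk}$ is then dominated by the integrable function $N|\eta|^{-\gamma}\min(|\eta|,1)^{2k}(1+|\eta|)$. Since $b_{kk}$ is real, it follows that
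$$
\varepsilon^\tau b_{kk}\to-\frac1{2\pi}\int_\fR|\eta|^{-\gamma}\Big(\frac{\eta}{2\gamma}(|h|^2)'-\alpha|h|^2\Big)d\eta=-\frac{c_\mu}{2\pi}\int_\fR|\eta|^{-\gamma}|h|^2\,d\eta<0.
$$
Here we integrated by parts. There are no boundary terms, because $|\eta|^{1-\gamma}|h|^2$ tends to zero both at the origin and at infinity.

Now suppose that $\tau=0$. Then $k/\gamma-\alpha=c_\mu$. If $|\xi|\to\infty$ and $\varepsilon|\xi|\to0$, then (\ref{K rho}), (\ref{dom 1}) and dominated convergence give
$$
\frac{|\xi|^\gamma\,\widehat{\cK f_k}(\xi)}{(i\xi)^k}\to c_\mu, \qquad \frac{\hat f_k(\xi)}{(i\xi)^k}\to1.
$$
Thus we can fix $R$ so large that $\Re\big(\widehat{\cK f_k}\,\overline{\hat f_k}\,\big)\geq c_\mu/(2|\xi|)$ whenever $R\leq|\xi|\leq(R\varepsilon)^{-1}$. By (\ref{dom 2}), the rest of the line contributes at most $N(1+\log R)$ to $b_{kk}$. This proves (\ref{bkk}).

\vspace{2mm}

{\bf Step 3}. If $j+l\leq2k-1$, then (\ref{dom 2}) yields
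$$
|b_{jl}|\leq I_\varepsilon:=N\int_0^{1/\varepsilon}(1+\xi)^{\tau-2}\,d\xi+N\varepsilon^{1-\tau}.
$$
The quantity $I_\varepsilon$ is $O(1)$ if $\tau<1$, is $O(\log(1/\varepsilon))$ if $\tau=1$, and is $O(\varepsilon^{1-\tau})$ if $\tau>1$. Since $\tau<2$, (\ref{bkk}) shows that $I_\varepsilon^2=o(|b_{kk}|)$ in all cases. Expanding along the last row and the last column, we find
$$
\det(b_{jl})=b_{kk}\big(\det M+o(1)\big)+O(I_\varepsilon^2),
$$
which is negative for small $\varepsilon$. The lemma is proved.
\end{proof}

\begin{corollary}
                    \label{sign cor}
There exist a real function $f\in C_c^\infty((-1,1))$ and $c_0>0$ such that
\begin{equation}
                    \label{sign}
|\cK f|\geq c_0 \quad\text{and}\quad f\,\cK f\geq0 \quad\text{on }\operatorname{supp}f,
\end{equation}
and
\begin{equation}
                    \label{nonzero}
\int_0^\infty e^{-s}s^{-\alpha}\hat f(s^{1/\gamma})\,ds\neq0.
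\end{equation}
\end{corollary}

\begin{proof}
The integral in (\ref{nonzero}) equals $\int\Psi f\,dy$, where
$$
\Psi(y):=\int_0^\infty e^{-s}s^{-\alpha}e^{-is^{1/\gamma}y}\,ds
$$
is continuous and $\Psi(0)>0$. Take $\varepsilon<1/k$ so small that Lemma \ref{det lemma} applies and $\Psi(y_j)\neq0$ for all $j$. The polynomial $\det(sI-K)$ is negative at $s=0$ and positive for large $s$. Hence $K$ has a positive eigenvalue with a real eigenvector $(e_j)$. The measure $f^0:=\sum_je_j\delta_{y_j}$ satisfies
$$
e_j\,(\cK f^0)(y_j)>0 \quad\text{whenever }e_j\neq0.
$$
These strict inequalities persist if one nonzero $e_j$ is changed slightly. So we may also assume that $\int\Psi\,df^0\neq0$. Let $f$ be the convolution of $f^0$ with a nonnegative mollifier. If the support of the mollifier is small enough, then (\ref{sign}) holds by Lemma \ref{cont lemma}, and (\ref{nonzero}) holds by the continuity of $\Psi$.
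\end{proof}

\mysection{Proof of Theorem \ref{high thm}}
                    \label{proof high}

Choose $\mu$ as in Section \ref{fund} with $\mu\geq1/p$, and take $f$ from Corollary \ref{sign cor}. We write $\sigma=-t$ and define
$$
F(t,x):=\sigma^{-\alpha-1/\gamma}f(x\sigma^{-1/\gamma}), \quad\text{so that}\quad \hat F(t,\xi)=\sigma^{-\alpha}\hat f(\sigma^{1/\gamma}\xi).
$$
For a large $T>1$, let $v$ be the solution of the constant coefficient problem
\begin{equation}
                    \label{v eq}
v_t+(-\Delta)^{\gamma/2}v=F \quad (-T<t<0), \qquad v(-T)=0.
\end{equation}
That is,
\begin{equation}
                    \label{v def}
\hat v(t,\xi)=\int_\sigma^Te^{-(r-\sigma)|\xi|^\gamma}r^{-\alpha}\hat f(r^{1/\gamma}\xi)\,dr.
\end{equation}
The function $v$ is real, and it is smooth in $t\in[-1,0)$ with values in every $H^n$.

\vspace{3mm}

{\bf Part I}. We construct the coefficient. Observe that
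$$
\frac{\partial}{\partial r}\big[r^{-\alpha}\hat f(r^{1/\gamma}\xi)\big]=r^{-\alpha-1}(\cD\hat f)(r^{1/\gamma}\xi).
$$
We take $r-\sigma$ as the variable of integration in (\ref{v def}) and differentiate in $\sigma$. This gives
$$
-\hat v_t=\int_\sigma^Te^{-(r-\sigma)|\xi|^\gamma}r^{-\alpha-1}(\cD\hat f)(r^{1/\gamma}\xi)\,dr-e^{-(T-\sigma)|\xi|^\gamma}T^{-\alpha}\hat f(T^{1/\gamma}\xi).
$$
If the integral is extended to $(\sigma,\infty)$, it becomes $\sigma^{-\alpha}\widehat{\cK f}(\sigma^{1/\gamma}\xi)$. Since $\hat f$ and $\cD\hat f$ are integrable, both the added part and the last term have $L_1(d\xi)$-norm at most $NT^{-\alpha-1/\gamma}$, with $N$ independent of $T$ and $\sigma$. Consequently, for $0<\sigma\leq1$ and all $x$,
$$
\big|-\sigma^{\alpha+1/\gamma}v_t(t,x)-(\cK f)(x\sigma^{-1/\gamma})\big|\leq NT^{-\alpha-1/\gamma}.
$$
Fix $T$ so that the right side is at most $c_0/2$. By (\ref{sign}), at the points of $\operatorname{supp}F$ with $-1\leq t<0$ we have
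\begin{equation}
                    \label{sign v}
|v_t|\geq\frac{c_0}2\,\sigma^{-\alpha-1/\gamma}, \qquad -Fv_t\geq0.
\end{equation}
Put $b:=-F/v_t$ on $\operatorname{supp}F$ and $b:=0$ elsewhere. Then $b$ is smooth on $[-1,0)\times\fR$, and $0\leq b\leq2\sup|f|/c_0$. By (\ref{v eq}),
$$
(-\Delta)^{\gamma/2}v=F-v_t=-(1+b)v_t.
$$
Hence $a:=1/(1+b)$ has the properties stated in the theorem, and
\begin{equation}
                    \label{nondiv}
v_t=-a(t,x)(-\Delta)^{\gamma/2}v, \qquad -1\leq t<0.
\end{equation}
Set $u:=Pv$. Since $d=1$, we have $P^*=\pm P$, and therefore
$$
u_t=-P(aP^*Pv)=-P(aP^*u)=-P^*(aPu).
$$
By uniqueness, $u$ coincides on $[-1,0)$ with the solution of (\ref{main eq}) with data $u_0:=u(-1)\in H^\infty$.

\vspace{3mm}

{\bf Part II}. We compute $u(0)$, which is the $L_2$-limit of $u(t)$ as $t\uparrow0$. Let $\sigma\downarrow0$ in (\ref{v def}) and substitute $s=r|\xi|^\gamma$. Since $\gamma/2-\gamma(1-\alpha)=\mu-1$, we obtain
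$$
\hat u(0,\xi)=P(\sgn\xi)\,|\xi|^{\mu-1}\int_0^{T|\xi|^\gamma}e^{-s}s^{-\alpha}\hat f(s^{1/\gamma}\sgn\xi)\,ds.
$$
Replacing the upper limit by $\infty$ changes the right side by an integrable function of $\xi$. The function so obtained is homogeneous of degree $\mu-1$, and it is not zero by (\ref{nonzero}). Its inverse Fourier transform is a nonzero homogeneous function of degree $-\mu$. Thus
$$
u(0,x)=c_\pm|x|^{-\mu}+O(1) \quad\text{for }\pm x>0, \qquad (c_+,c_-)\neq(0,0).
$$
As $\mu p\geq1$, this function is not in $L_p(-1,1)$. The theorem is proved.

\mysection{Proofs of Theorems \ref{second thm} and \ref{quasi thm}}
                    \label{proof second}

Both theorems follow from one construction. Let $\beta\in\fC\setminus\{0,1\}$. We call a smooth path $z:[0,1]\to\fC\setminus\{0\}$ \emph{admissible} if
$$
z(0)=1, \quad z(1)=\beta, \quad z'(0)z'(1)\neq0, \quad z(\lambda)\notin\{1,\beta\}\ \text{ for }0<\lambda<1.
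$$
For such a path the functions
$$
E(\lambda):=\frac{z(z-1)}{\lambda}, \qquad \kappa(\lambda):=\frac{1-\lambda}{\lambda}\cdot\frac{z(z-1)}{z-\beta}
$$
extend smoothly to $[0,1]$ and have no zeros there. Their relevant boundary values are
\begin{equation}
                    \label{ends}
E(0)=z'(0), \qquad \kappa(0)=\frac{z'(0)}{1-\beta}, \qquad \kappa(1)=\frac{\beta(1-\beta)}{z'(1)}.
\end{equation}

For $\varepsilon\in(0,1/4)$ choose $\eta\in C^\infty([0,1])$ such that $\varepsilon\leq\eta\leq2$, $\eta=\varepsilon$ on $[\varepsilon,1-\varepsilon]$, and $\eta=2$ near both endpoints. Let $\lambda(y)$, $y>0$, be the solution of
$$
y\lambda'=\eta(\lambda)\lambda(1-\lambda), \qquad \lambda(1)=1/2.
$$
It increases from $0$ to $1$. The ratio $\lambda/(1-\lambda)$ is a constant multiple of $y^2$ for small $y$, and again for large $y$. Hence $\lambda$ extends to a smooth even function on $\fR$, and
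\begin{equation}
                    \label{J}
y^2=J(\lambda)\frac{\lambda}{1-\lambda},
\end{equation}
where $J\in C^\infty([0,1])$ is positive and is constant near each endpoint. Define
$$
V(y):=y\exp\Big(\int_0^y\frac{z(\lambda(s))-1}{s}\,ds\Big), \qquad v(t,x):=|t|^{\beta/2}\,V\big(x/\sqrt{|t|}\big),\quad t<0.
$$
The function $V$ is smooth and odd. We also put
$$
S(\lambda):=E(\lambda)+\eta(\lambda)(1-\lambda)z'(\lambda).
$$

\begin{lemma}
                    \label{path lemma}
Let $z$ be admissible and let $\varepsilon$ be small enough.

(i) The function $A:=JE/(2\kappa S)$ is smooth and has no zeros on $[0,1]$. Moreover, $|\arg(A\kappa)|\leq N\varepsilon$, where $N$ depends only on $z$.

(ii) For $t<0$ we have $v_t=A\big(\lambda(x/\sqrt{|t|})\big)v_{xx}$.

(iii) The function $v$ extends smoothly to $((-\infty,0]\times\fR)\setminus\{(0,0)\}$, and $v(0,x)=c\sgn(x)|x|^\beta$ with $c\neq0$.
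\end{lemma}

\begin{proof}
(i) On $[\varepsilon,1]$ either $\eta=\varepsilon$ or $1-\lambda\leq\varepsilon$, so $S/E=1+O(\varepsilon)$. On $[0,\varepsilon]$ we have $S/E=1+\eta+O(\varepsilon)$, because $E(0)=z'(0)$. In both cases $S\neq0$ and $|\arg(S/E)|\leq N\varepsilon$.

(ii) By the definition of $V$,
\begin{equation}
                    \label{V der}
yV'=zV, \qquad y^2V''=\big(y\lambda'z'+z^2-z\big)V=\lambda SV,
\end{equation}
where $z$, $z'$ and $S$ are evaluated at $\lambda(y)$. By (\ref{J}), for $y\neq0$,
$$
\frac{yV'-\beta V}{2V''}=\frac{y^2(z-\beta)}{2\lambda S}=\frac{J(z-\beta)}{2(1-\lambda)S}=A.
$$
It remains to note that $v_t=\frac12|t|^{\beta/2-1}(yV'-\beta V)$ and $v_{xx}=|t|^{\beta/2-1}V''$ at $y=x/\sqrt{|t|}$.

(iii) For large $|y|$, the difference $z(\lambda(y))-\beta$ is a smooth function of $y^{-2}$ which vanishes at $y^{-2}=0$. Hence
\begin{equation}
                    \label{tail}
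V(y)=\sgn(y)|y|^\beta\,W(y^{-2})
\end{equation}
for large $|y|$, where $W$ is smooth up to $0$ and $W(0)\neq0$. Thus $v(t,x)=\sgn(x)|x|^\beta W(|t|/x^2)$ when $|t|/x^2$ is small. The lemma is proved.
\end{proof}

\vspace{2mm}

{\bf Proof of Theorem \ref{second thm}}

\vspace{2mm}

{\bf Part I}. Put $\mu:=1/p$, $\beta:=1-\mu$ and $R:=\sqrt{\mu\beta}$, so that $\mu<R<\beta$. With $X:=z-\beta$ we have
\begin{equation}
                    \label{jouk}
\frac{z(z-1)}{z-\beta}=1-2\mu+X-\frac{R^2}{X}.
\end{equation}
Let $X$ run along the real axis from $\mu$ to $R$, then along the upper half of the circle $|X|=R$ to $-R$, and then along the real axis to $0$.

On the first segment the right side of (\ref{jouk}) increases from $0$ to $1-2\mu$. On the last segment it increases from $1-2\mu$ to $\infty$. At $X=Re^{i\theta}$ it equals $1-2\mu+2iR\sin\theta$. Since $(1-2\mu)^2+4R^2=1$, the argument of this number lies between $0$ and $\arccos(1-2\mu)$, and $\arccos(1-2\mu)<\varphi$ by hypothesis. The largest argument occurs at $X=iR$, a critical point of (\ref{jouk}).

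We round off the two corners and parametrize the curve smoothly with $z'(0)>0$ and $z'(1)>0$. The resulting path is admissible, and by (\ref{ends}) we have $|\arg\kappa|<\varphi$ on the closed interval $[0,1]$. By Lemma \ref{path lemma}, for small $\varepsilon$ we also have $|\arg A|<\varphi$ on $[0,1]$, and $A(1)>0$ because $S(1)=E(1)$. The function $v_x$ solves
\begin{equation}
                    \label{ancient}
(v_x)_t=\big(A(\lambda(x/\sqrt{|t|}))\,(v_x)_x\big)_x, \qquad v_x(0,x)=c\beta|x|^{-1/p}.
\end{equation}

\vspace{2mm}

{\bf Part II}. We localize this solution. Take $\zeta_1,\zeta_2\in C_c^\infty(\fR)$ such that $\zeta_1=1$ near $[-1,1]$, $\operatorname{supp}\zeta_1\subset(-2,2)$, and $\zeta_2=1$ on $[-3,3]$. For $\delta\in(0,1)$ let $h$ be the bounded solution of
$$
h_t=A(1)h_{xx} \quad (t>-\delta), \qquad h(-\delta)=\zeta_2v(-\delta),
$$
and put $\tilde v:=\zeta_1v+(1-\zeta_1)h$.

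The initial data of $h$ are bounded uniformly in $\delta$. As $\delta\to0$ they converge to $v(0,\cdot)$ with all derivatives on $\{1/2\leq|x|\leq3\}$. Therefore, uniformly on $Z:=[-\delta,0]\times\{1\leq|x|\leq2\}$, both $h$ and $v$ converge to $v(0,\cdot)$ together with two derivatives in $x$, and both $h_t$ and $v_t$ converge to $A(1)v_{xx}(0,\cdot)$. Since $v_{xx}(0,x)\neq0$, for small $\delta$ we have $\tilde v_{xx}\neq0$ on $Z$, and $\tilde v_t/\tilde v_{xx}$ is as close to $A(1)$ as we wish. Fix such a $\delta$ and define
$$
a(t,x):=\begin{cases}A(\lambda(x/\sqrt{|t|})), & |x|\leq1,\\ \tilde v_t/\tilde v_{xx}, & 1\leq|x|\leq2,\\ A(1), & |x|\geq2.\end{cases}
$$
This coefficient is smooth on $[-\delta,0)\times\fR$, its modulus is bounded above and below, $|\arg a|\leq\varphi$, and $\tilde v_t=a\tilde v_{xx}$. The function $u:=\tilde v_x$ solves $u_t=(au_x)_x$. For $t<0$ it is smooth and rapidly decreasing in $x$. Moreover, $u(-\delta)\in C_c^\infty$, and $u(0,x)=c\beta|x|^{-1/p}$ for $0<|x|\leq1$. After a parabolic dilation the initial time becomes $-1$. The theorem is proved.

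\vspace{3mm}

{\bf Proof of Theorem \ref{quasi thm}}

\vspace{2mm}

Take $\beta:=1-2i$ and consider the polygonal line
$$
1\ \longrightarrow\ \tfrac12+\tfrac i2\ \longrightarrow\ \tfrac12-2i\ \longrightarrow\ 1-2i.
$$
Writing $z-1=q=q_1+iq_2$, we have
$$
\Re\big[z(z-1)\overline{(z-\beta)}\,\big]=|q|^2(1+q_1)+2q_2(1+2q_1).
$$
On the first side, except at $z=1$, this is positive because $q_2>0$ and $q_1\geq-1/2$. On the second side it equals $|q|^2/2$. On the third side it equals $q_1(q_1^2+q_1-4)$, which is positive for $-1/2\leq q_1<0$.

We round off the corners and parametrize so that $z'(0)$ is a positive multiple of $-1+i$ and $z'(1)>0$. The path is admissible, and $\Re z<1$ on $(0,1)$. By (\ref{ends}), $\kappa(0)$ and $\kappa(1)$ are positive multiples of $1+i$ and $4+2i$ respectively. Thus $\Re\kappa>0$ on $[0,1]$, and by Lemma \ref{path lemma} we have $\Re A>0$ on $[0,1]$ for small $\varepsilon$. Put
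$$
w:=V', \qquad u(t,x):=v_x(t,x)=|t|^{-i}\,w\big(x/\sqrt{|t|}\big).
$$
Then $u_t=(Au_x)_x$ with $A=A(\lambda(x/\sqrt{|t|}))$. Since $\Re\beta=1$, (\ref{tail}) shows that $w$ and all its derivatives are bounded. Together with Lemma \ref{path lemma} (iii), this shows that $u$ is bounded and satisfies (i) and (ii).

It remains to express $A$ as a function of $|u|=|w|$. The function $w=zV/y$ is even and has no zeros. By (\ref{V der}),
\begin{equation}
                    \label{w der}
\frac{yw'}{w}=\frac{\lambda S}{z}=z-1+\eta\lambda(1-\lambda)\frac{z'}{z}.
\end{equation}
Regarding $\log|w|$ as a function of $\lambda$, we get
\begin{equation}
                    \label{mono}
\frac{d\log|w|}{d\lambda}=\frac{G(\lambda)}{\eta(\lambda)}+\Re\frac{z'}{z}, \qquad G(\lambda):=\frac{\Re z-1}{\lambda(1-\lambda)}.
\end{equation}
The function $G$ is smooth and strictly negative on $[0,1]$, with $G(0)=\Re z'(0)$ and $G(1)=-z'(1)$. We check that (\ref{mono}) is strictly negative on $[0,1]$ if $\varepsilon$ is small.

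On $[\varepsilon,1-\varepsilon]$ the term $G/\eta=G/\varepsilon$ dominates. On $[0,\varepsilon]$ both terms are negative, since $\Re z'(0)<0$. On $[1-\varepsilon,1]$ we use $\eta\leq2$ and $\Re(1/\beta)=1/5$, and find that (\ref{mono}) is at most
$$
-\frac{z'(1)}2+\frac{z'(1)}5+O(\varepsilon)<0.
$$

Consequently $|w(y)|^2=\Phi(\lambda(y))$, where $\Phi$ is a smooth diffeomorphism of $[0,1]$ onto a compact interval $I\subset(0,\infty)$. Define $a:=A\circ\Phi^{-1}$ on $I$. Extend it to a smooth function on $\fR$ which has positive real part and is constant outside a bounded set. Then $u$ solves (\ref{quasi eq}). The theorem is proved.

\mysection{Proof of Theorem \ref{char thm}}
                    \label{proof char}

{\bf Part I}. Assume (\ref{main cond}). For $p=2$ the assertion is the energy inequality. Let $\gamma=2$ and $|1-2/p|\leq\cos\varphi$. We use the following known fact (see \cite{CM,CD}): if $a=a(x)$ is bounded, $\inf\Re a>0$, and $\Re a\geq|1-2/p|\,|a|$, then the semigroup generated by $\operatorname{div}(a\nabla\cdot)$ is contractive on $L_p(\fR^d)$.

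For a general $a$, let $a_n$ be obtained by averaging $a$ in $t$ over the dyadic intervals of length $2^{-n}$. The sector $\{|\arg\zeta|\leq\varphi\}$ is convex, so $U_{a_n}$ is a product of $L_p$-contractions. Also, $a_n\to a$ boundedly and almost everywhere, and $\Re a_n\geq\nu\cos\varphi$. By the energy inequality,
$$
\|U_{a_n}u_0-U_au_0\|_{L_2}\leq N\|(a_n-a)\nabla u\|_{L_2((-1,0)\times\fR^d)}\to0.
$$
By Fatou's lemma, $U_a$ is a contraction on $L_p$.

\vspace{3mm}

{\bf Part II}. Assume that (\ref{main cond}) fails. The adjoint of $U_a$ is $U_{\tilde a}$, where $\tilde a(t,x)=\overline{a(-1-t,x)}$, and (\ref{main cond}) is unchanged when $p$ is replaced by its conjugate. So we may assume $p>2$. Theorem \ref{high thm} or Theorem \ref{second thm} gives a coefficient $a(t,x^1)$ and a one-dimensional solution $u^1(t,x^1)$ with
$$
u^1(-1)\in L_2\cap L_p, \qquad u^1(0)\notin L_p.
$$
This settles the case $d=1$.

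Let $d\geq2$, write $x=(x^1,x')$, and suppose that $U_a$ is bounded on $L_p(\fR^d)$ for the same coefficient $a(t,x^1)$. Let $P_\varepsilon$ be the operator with the symbol $P(\xi^1,\varepsilon\xi')$. Fix a nonzero $\zeta\in C_c^\infty(\fR^{d-1})$, and let $u^\varepsilon$ solve
$$
u^\varepsilon_t=-P_\varepsilon^*(aP_\varepsilon u^\varepsilon), \qquad u^\varepsilon(-1,x)=u^1(-1,x^1)\zeta(x').
$$
A dilation in $x'$ transforms this equation into (\ref{main eq}). Hence $\|u^\varepsilon(0)\|_{L_p}$ is bounded uniformly in $\varepsilon$.

By the energy inequality, $u^\varepsilon$ is bounded in $L_\infty((-1,0);L_2)$ and $P_\varepsilon u^\varepsilon$ is bounded in $L_2((-1,0)\times\fR^d)$. Along a sequence $\varepsilon\to0$, the functions $u^\varepsilon$, $P_\varepsilon u^\varepsilon$ and $u^\varepsilon(0)$ converge weakly. Testing with functions whose Fourier transforms in $x$ have compact support, we see that the limits are $u$, $P_0u$ and $u(0)$, where $u$ is a finite energy solution of $u_t=-P_0^*(aP_0u)$ with the same initial data. By uniqueness, $u=u^1(t,x^1)\zeta(x')$. The $L_p$-norm is weakly lower semicontinuous, so $u^1(0)\in L_p(\fR)$. This is a contradiction. The theorem is proved.

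\mysection{Applications}
                    \label{appl}

Whenever (\ref{main cond}) fails, Theorem \ref{char thm} provides an operator $U_a$ whose kernel is not dominated by any integrable function of $x-y$. In particular, the heat kernel bounds of \cite{Da95,AMT} do not extend to time-dependent coefficients in any dimension.

We turn to real quasilinear systems. Identifying $\fC$ with $\fR^2$, equation (\ref{quasi eq}) is a uniformly parabolic system of two equations. Its matrix can be made symmetric.

\begin{corollary}
                    \label{sym cor}
There is a smooth map $B$ from $\fR^2$ into the symmetric positive definite $2\times2$ matrices, equal to the identity outside a compact set, such that the function $u$ of Theorem \ref{quasi thm} solves $u_t=(B(u)u_x)_x$ for $t<0$.
\end{corollary}

\begin{proof}
The values of $u$ lie in the closed annulus $\{\zeta\in\fC:|\zeta|^2\in I\}$. On this annulus let $e(\zeta)$ be the unit vector in the direction of $\zeta S/z$, where $S/z$ is evaluated at $\lambda=\Phi^{-1}(|\zeta|^2)$. It depends smoothly on $\zeta$. By (\ref{w der}), $u_x$ is a real multiple of $e(u)$ at every point.

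Write $a(|\zeta|^2)=a_1+ia_2$, and let $B(\zeta)$ have the matrix
$$
\begin{pmatrix}a_1&a_2\\ a_2&(1+a_2^2)/a_1\end{pmatrix}
$$
in the orthonormal basis $(e(\zeta),ie(\zeta))$. Then $B$ is symmetric and positive definite, and $Be=(a_1+ia_2)e$. Hence $B(u)u_x=a(|u|^2)u_x$. A partition of unity extends $B$ to $\fR^2$ as required.
\end{proof}

With two more components, a quasilinear system on the line can also lose integrability.

\begin{corollary}
                    \label{unbounded cor}
Let $p\in(2,\infty)$, and let $a$ and $u$ be as in Theorem \ref{quasi thm}. There is a smooth bounded function $\tilde a:\fR\to\fC$ with $\inf\Re\tilde a>0$ such that the system
$$
u_t=\big(a(|u|^2)u_x\big)_x, \qquad \tilde u_t=\big(\tilde a(|u|^2)\tilde u_x\big)_x
$$
has a solution $(u,\tilde u)$ which is smooth and bounded at each time $t<0$, and $\tilde u(0,x)=c|x|^{-1/p}$ with $c\neq0$.
\end{corollary}

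\begin{proof}
Choose $\varphi<\pi/2$ with $\cos\varphi<1-2/p$, and let $\tilde u$ be the self-similar solution (\ref{ancient}). By (\ref{J}), its coefficient is a smooth function of $y^2/(1+y^2)\in[0,1]$, where $y=x/\sqrt{|t|}$. By (\ref{J}) and the proof of Theorem \ref{quasi thm}, $y^2/(1+y^2)$ is a smooth function of $|u|^2\in I$. We define $\tilde a$ on $I$ by composition and extend it to $\fR$ as before.
\end{proof}

Finally we return to the equation in (\ref{int 2}). For $a=a(t)$, solutions with smooth data have $(-\Delta)^{\gamma/2}v\in L_p$ for every $p\geq 2$. No exponent $p>2$ survives when $a$ also depends on $x$.

\begin{corollary}
                    \label{maxreg cor}
Let $d=1$, $\gamma>2$ and $p\in(2,\infty)$. There exist a real coefficient $a$ with $0<\nu\leq a\leq1$ and a solution $v$ of (\ref{nondiv}) with $v(-1)\in H^\infty$ such that $(-\Delta)^{\gamma/2}v$ belongs to $L_2((-1,0)\times\fR)$ but not to $L_p((-1,0)\times\fR)$.
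\end{corollary}

\begin{proof}
Take $a$ and $v$ from Section \ref{proof high}, with $\mu$ so close to $1/2$ that $p(\gamma/2+\mu)\geq\gamma+1$. The function $(-\Delta)^{\gamma/2}v=\pm Pu$ is square integrable by the energy inequality. By (\ref{v eq}) and (\ref{sign v}), we have $|(-\Delta)^{\gamma/2}v|\geq|F|$. Since $\alpha+1/\gamma=(\gamma/2+\mu)/\gamma$,
$$
\int_{-1}^0\int_\fR|F|^p\,dx\,dt=\|f\|_{L_p}^p\int_0^1\sigma^{(1-p(\gamma/2+\mu))/\gamma}\,d\sigma=\infty.
$$
The corollary is proved.
\end{proof}

\end{document}
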